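\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\DL}{\mathcal{D}_{\mathcal L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\qs}{\mathfrak{q}^*}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent{\bf\emph{#1}:}}

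\begin{document}

\title[Sobolev exponent for sums of fractional $p$-Laplacians]{The Sobolev exponent for sums of fractional $p$-Laplacians and the symmetry of critical solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive continuous weak solutions of
\[
\sum_{i=1}^n(-\Delta_{p_i})^{s_i}u=u^q\quad\text{in }\RN,
\]
where the orders $s_i\in(0,1]$ and the exponents $p_i\in(1,N/s_i)$ are arbitrary. Let $p_i^*=Np_i/(N-s_ip_i)$ and $\qs=\min_ip_i^*-1$. We prove that there is no solution for $0<q<\qs$, with no condition at infinity, and that there is a bounded solution for every $q>\qs$. At $q=\qs$, a solution of finite energy, or of energy $o(\log R)$ in $B_R$, can exist only if all the $p_i^*$ coincide, and it is radially symmetric as soon as one order is fractional. In particular, the positive finite-energy solutions of the critical fractional $p$-Laplace equation are radial for all $s\in(0,1)$ and all $p\in(1,N/s)$. The main tool is a local Pohozaev inequality for continuous super-solutions, with a remainder that measures their asymmetry.
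\end{abstract}
\maketitle

%=====================================================================
\section{Introduction}

Blow-up arguments for elliptic problems with a power source lead to two questions about positive solutions in the whole space. One has to know for which powers they exist, and what they look like at the first such power.

For the local equation $-\Delta_pu=u^q$, $1<p<N$, the first question was answered by Gidas and Spruck \cite{GS81} for $p=2$ and by Serrin and Zou \cite{SZ02} in general. The threshold is the \emph{Sobolev exponent} $\frac{Np}{N-p}-1$, which is larger than the Serrin exponent $\frac{N(p-1)}{N-p}$ governing super-solutions. At the threshold the solutions are radial. We refer to \cite{CGS89} for $p=2$, to \cite{Sci16,Vet16} for solutions of finite energy, and to \cite{Zha26} for recent work without this assumption.

For the fractional $p$-Laplacian
\[
(-\Delta_p)^su(x)=2\,\mathrm{p.v.}\!\int_{\RN}\frac{\Psi_p(u(x)-u(y))}{|x-y|^{N+sp}}\,dy,\qquad\Psi_p(t)=|t|^{p-2}t,
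\]
with $p\ne2$, there is neither a Kelvin transform nor a Bochner formula. The subcritical Liouville theorem was obtained only very recently, by Wang and Xie \cite{WX1}, following OpenAI's work on the Lane--Emden conjecture \cite{OAI26} and the work of Lu and Zhang on the $p$-Laplacian \cite{LZ26}. The critical equation
\begin{equation}\label{eq:crit}
(-\Delta_p)^su=u^{\frac{Np}{N-sp}-1}\quad\text{in }\RN
\end{equation}
is less well understood. Its solutions are classified for $p=2$ \cite{CLO06}, and the extremals of the Sobolev inequality are radial for every $p$ \cite{BMS16}. Xu and Yang \cite{XY26} proved by moving planes that finite-energy solutions are radial when $1<p\le2$; see also \cite{Hardy26} for the equation with a Hardy potential. For $p>2$, the moving plane arguments of \cite{CL18,BRS26} need solutions of class $C^{1,1}$ or $C^1$. Regularity is an obstacle even for the Pohozaev identity, which Ortega \cite{Ort26} proved in bounded domains under the restriction $s>\frac12-\frac1p$.

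Our starting point is the paper \cite{DPQ26} of Del Pezzo, Pichucho and Quaas on the sums
\[
\Lc u\coloneqq\sum_{i=1}^n(-\Delta_{p_i})^{s_i}u,\qquad(-\Delta_p)^1\coloneqq-\Delta_p.
\]
They showed that the Serrin exponent of $\Lc$ is the least of the Serrin exponents of its terms, whatever these terms are. The endpoint was added in \cite{Serrin26}. For solutions, Barrios, Del Pezzo and Quaas \cite{BDPQ25} conjectured the threshold for the linear operator $-\Delta+(-\Delta)^s$, and this was confirmed in \cite{SWX26,WX2}. For the mixed $(p,q)$-Laplacian, existence and nonexistence in the energy space are studied in \cite{MGS26}.

\medskip
\noindent\textbf{Aim of this paper.} We determine the threshold for the equation
\begin{equation}\label{eq:LE}
\Lc u=u^q\quad\text{in }\RN
\end{equation}
for all the operators considered in \cite{DPQ26}, and we prove a symmetry theorem at the threshold which uses no regularity beyond continuity. Throughout,
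\[
N\ge2,\qquad s_i\in(0,1],\qquad p_i\in(1,\infty),\qquad s_ip_i<N,
\]
and we write
\[
p_i^*\coloneqq\frac{Np_i}{N-s_ip_i},\qquad P_-\coloneqq\min_ip_i^*,\qquad P_+\coloneqq\max_ip_i^*,\qquad\qs\coloneqq P_--1.
\]
Solutions are continuous and non-negative, and they satisfy the equation weakly (Definition~\ref{def:weak}).

\medskip
\noindent\textbf{Main results.} The first theorem identifies $\qs$ as the Sobolev exponent of $\Lc$.

\begin{theorem}[The Sobolev exponent]\label{thm:main}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0<q<\qs$, the only solution of \eqref{eq:LE} is $u\equiv0$.
\item If $q>\qs$, or if $q=\qs$ and $P_-=P_+$, then \eqref{eq:LE} has a bounded, positive, radially non-increasing solution.
\end{enumerate}
\end{theorem}

The second theorem describes the threshold itself.

\begin{theorem}[Rigidity at the Sobolev exponent]\label{thm:sym}
Let $q=\qs$, and let $u\not\equiv0$ be a solution of \eqref{eq:LE} such that
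\begin{equation}\label{eq:log}
\liminf_{R\to\infty}\frac1{\log R}\int_{B_R}u^{q+1}\,dx=0.
\end{equation}
Then $p_1^*=\dots=p_n^*$. If $s_i<1$ for some $i$, then $u$ is radially symmetric and non-increasing about a point.
\end{theorem}

If all the orders equal $1$ and all the $p_i^*$ coincide, then $\Lc$ is a multiple of one $p$-Laplacian, and the local results quoted above apply. For a single fractional operator we obtain the following statement.

\begin{corollary}[One operator]\label{cor:single}
Let $s\in(0,1)$ and $1<p<N/s$. Every non-negative weak solution $u\in L^{Np/(N-sp)}(\RN)$ of \eqref{eq:crit} with $[u]_{W^{s,p}(\RN)}<\infty$ is radially symmetric and non-increasing about a point.
\end{corollary}

This extends the symmetry theorem of \cite{XY26} to all $p>2$. It includes the range $s\le\frac12-\frac1p$, in which we know of no earlier proof of either symmetry or the Pohozaev identity for \eqref{eq:crit}.

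\medskip

Let us describe the mechanism. Slice the super-level sets of $u$ by parallel lines, and expand each of the resulting intervals about its own midpoint. This deformation was introduced by Wang and Xie \cite{WX1}. It is a stretching followed by Brock's continuous Steiner symmetrization \cite{Bro95,Bro00}. Each of these two operations may move a rough function by much more than the deformation parameter. Their composition, however, only increases $u$, so its size in $L^1$ is known exactly. For a solution of $\Lc u=f(u)$ with finite energies $E_i(u)$, it leads to an inequality of the form
\begin{equation}\label{eq:intro}
\int_{\RN}F(u)\,dx+c\,\A\le\sum_{i=1}^n\frac{E_i(u)}{p_i^*},\qquad F(t)=\int_0^tf.
\end{equation}
The new term $\A\ge0$ records the energy saved by the symmetrization, and it vanishes only for radial functions. At the critical exponent the equation forces $\A=0$. Thus we never have to show that the symmetrization alone is an admissible variation.

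To localize \eqref{eq:intro}, the argument of \cite{WX1} uses the potential of the truncated source, the homogeneity of the operator and its potential theory. For $\Lc$ there is no homogeneity, and some $p_i$ may exceed $q+1$. Instead, we keep $u$ unchanged in a ball and continue it outside by a function below $u$ of almost least energy. Such a function still behaves like a super-solution, and no regularity is required of it. This gives Proposition~\ref{prop:poh}. The error terms are controlled by a weak Harnack inequality for $\Lc$ which is uniform in the scale and in the size of $u$ (Proposition~\ref{prop:harnack}).

Theorem~\ref{thm:main}(i) is due to \cite{SZ02,WX1} when $n=1$, and Theorem~\ref{thm:main} is due to \cite{SWX26,WX2} for $-\Delta+(-\Delta)^s$. For the latter operator those papers also exclude $q=\qs$ without any growth condition. We do not treat critical solutions for which \eqref{eq:log} fails. Condition \eqref{eq:log} holds if $u\in L^{q+1}$ or if $u=o(|x|^{-N/(q+1)})$, and it just fails for the scale-invariant decay $|x|^{-N/(q+1)}$.

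\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:prelim} contains the notation and the local estimates. The Pohozaev inequality is proved in Section~\ref{sec:poh}. Parts (ii) and (i) of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:existence} and~\ref{sec:liouville}, the latter for more general nonlinearities. Section~\ref{sec:sym} is devoted to Theorem~\ref{thm:sym} and Corollary~\ref{cor:single}, and Section~\ref{sec:examples} to examples.

%=====================================================================
\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Energies and weak solutions}
An index $i$ is \emph{fractional} if $s_i<1$ and \emph{local} if $s_i=1$. In these two cases we set, for an open set $D$,
\[
E_i(u;D)\coloneqq\iint_{D\times D}\frac{|u(x)-u(y)|^{p_i}}{|x-y|^{N+s_ip_i}}\,dx\,dy,\qquad E_i(u;D)\coloneqq\int_D|\nabla u|^{p_i}\,dx,
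\]
respectively. We put $E\coloneqq\sum_iE_i$ and $J\coloneqq\sum_iE_i/p_i$, and we omit $D$ when $D=\RN$. The first variation of $J$ is $\E=\sum_i\E_i$, where $\E_i(u,\varphi)$ is, respectively,
\[
\iint_{\RN\times\RN}\frac{\Psi_{p_i}(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{N+s_ip_i}}\,dx\,dy,\qquad\int_{\RN}\Psi_{p_i}(\nabla u)\cdot\nabla\varphi\,dx.
\]
As in \cite{DPQ26}, $\DL$ is the set of all $u\in\bigcap_iW^{s_i,p_i}_{\rm loc}(\RN)$ such that $\int|u|^{p_i-1}(1+|x|)^{-N-s_ip_i}dx<\infty$ for each fractional $i$. A \emph{test function} is a bounded, compactly supported $\varphi$ with $E(\varphi)<\infty$. For $u\in\DL$ and such $\varphi$, the integrals above converge absolutely.

\begin{definition}\label{def:weak}
For $u\in\DL$ and $g\in L^1_{\rm loc}$, we write $\Lc u\ge g$ if $\E(u,\varphi)\ge\int g\varphi$ for all non-negative test functions, and $\Lc u=g$ if equality holds. A \emph{solution} (\emph{super-solution}) of $\Lc u=f(u)$ is a non-negative $u\in\DL\cap C(\RN)$ with $\Lc u=f(u)$ (with $\Lc u\ge f(u)$).
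\end{definition}

By mollification, it is equivalent to use only $\varphi\in C_c^\infty(\RN)$. We use the Sobolev embeddings $W^{s_i,p_i}\subset L^{p_i^*}$ in balls and their homogeneous versions in $\RN$ without comment \cite{DNPV12}. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $N$ and the pairs $(s_i,p_i)$.

The lack of homogeneity is handled through the function
\[
\Lambda(k,r)\coloneqq\sum_{i=1}^nk^{p_i}r^{-s_ip_i}.
\]
An index is \emph{dominant} for $(k,r)$ if it gives a largest term of this sum. When $u\ge0$ is fixed we write
\[
X(\rho)\coloneqq E(u;B_\rho),\qquad Y(\rho,\delta)\coloneqq\int_{B_\rho}\Lambda(u,\delta)\,dx,\qquad m(\rho)\coloneqq\min_{\overline{B_\rho}}u.
\]

\subsection{Cut-off estimates}
Given $\rho,\delta>0$, let $\eta$ be a $(2/\delta)$-Lipschitz function with $\one_{B_\rho}\le\eta\le\one_{B_{\rho+\delta/2}}$. For fractional $i$,
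\begin{equation}\label{eq:eta}
\int_{\RN}\frac{|\eta(x)-\eta(y)|^{p_i}}{|x-y|^{N+s_ip_i}}\,dy\le C\delta^{-s_ip_i}.
\end{equation}
Applying the product rule to the pairs outside $B_\rho\times B_\rho$, we find that every non-negative $u\in\DL$ satisfies
\begin{equation}\label{eq:cut}
E(\eta u)-X(\rho)\le C\big[X(\rho+\delta)-X(\rho)+Y(\rho+\delta,\delta)\big].
\end{equation}

Let $b\coloneqq\max_ip_i$. For $1<p\le b$, $a,a'\ge0$ and $h,h'\in[0,1]$ we have
\begin{equation}\label{eq:alg}
\Psi_p(a-a')(h^ba-h'^ba')\ge-C\max\{a,a'\}^p|h-h'|^p.
\end{equation}
Indeed, we may assume $a\ge a'$ and $h<h'$. The left-hand side is then at least
\[
h'^b(a-a')^p-b\,h'^{b-1}(a-a')^{p-1}a\,|h-h'|,
\]
and Young's inequality applies because $(b-1)\frac p{p-1}\ge b$. Likewise, $\Psi_p(\nabla w)\cdot\nabla(\eta^bw)\ge-Cw^p|\nabla\eta|^p$ for $w\ge0$.

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Let $0\le u\in\DL$ satisfy $\Lc u\ge g\ge0$. Let $k,\rho,\delta>0$ and $w\coloneqq(k-u)_+$. Then, for concentric balls,
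\[
E(w;B_\rho)+\int_{B_\rho}w(x)\Big(g(x)+\sum_{s_i<1}\int_{\RN}\frac{(u(y)-k)_+^{p_i-1}}{|x-y|^{N+s_ip_i}}\,dy\Big)dx\le C\Lambda(k,\delta)\,|\{u<k\}\cap B_{\rho+\delta}|.
\]
\end{lemma}

\begin{proof}
With $\varphi=\eta^bw$ we have $\int g\varphi+\E(k-u,\varphi)\le0$. Let $i$ be fractional, and consider the numerator in $\E_i(k-u,\varphi)$. It vanishes if $u\ge k$ at both points. If $u(x)<k\le u(y)$, it is at least
\[
\tfrac12\big(w(x)^{p_i-1}+(u(y)-k)^{p_i-1}\big)\varphi(x).
\]
Suppose that $u<k$ at both points. On $B_\rho\times B_\rho$ the numerator equals $|w(x)-w(y)|^{p_i}$. Elsewhere it is at least $-Ck^{p_i}|\eta(x)-\eta(y)|^{p_i}$ by \eqref{eq:alg}, and this vanishes unless one of the points lies in $B_{\rho+\delta}$. By \eqref{eq:eta}, the negative contributions add up to at most $Ck^{p_i}\delta^{-s_ip_i}|\{u<k\}\cap B_{\rho+\delta}|$. For local $i$ we use the local version of \eqref{eq:alg}. It remains to sum over $i$.
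\end{proof}

\subsection{A weak Harnack inequality}
The next proof follows De Giorgi's scheme; see \cite{DKP14,Coz17} for one nonlocal operator. At each level and scale we retain only the dominant term on the left-hand side of Lemma~\ref{lem:cacc}.

\begin{proposition}[Weak Harnack inequality]\label{prop:harnack}
Let $0\le u\in\DL\cap C(\RN)$, $u\not\equiv0$, satisfy $\Lc u\ge g\ge0$. Then $u>0$. There is $\gamma\in(0,1)$, depending only on $N$ and the $(s_i,p_i)$, such that for every ball $B=B_r(x_0)$, with $m\coloneqq\min_{\overline B}u$,
\begin{gather}
|\{u\ge\tau\}\cap B|\le C(m/\tau)^\gamma r^N\qquad\text{for all }\tau>0,\label{eq:weak}\\
\operatorname*{ess\,inf}_Bg+\sum_{s_i<1}\int_{\RN\setminus B}\frac{u(y)^{p_i-1}}{|y-x_0|^{N+s_ip_i}}\,dy\le C\sum_{i=1}^nm^{p_i-1}r^{-s_ip_i}.\label{eq:tail}
\end{gather}
\end{proposition}

\begin{proof}
In the first two steps, for a level $k>0$, we let $j$ be dominant for $(k,r)$ and $v\coloneqq u(x_0+r\,\cdot)/k$.

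\step{Step 1} There is $\varepsilon_0>0$ such that $|\{v<1\}\cap B_2|\le\varepsilon_0$ implies $v\ge\frac12$ in $B_1$. Since $s_ip_i<N$, Lemma~\ref{lem:cacc} gives
\[
E_j((h-v)_+;B_\rho)\le C\delta^{-N}|\{v<h\}\cap B_{\rho+\delta}|\qquad\text{for }h,\delta\in(0,1].
\]
Let $\rho_l=1+2^{-l}$ and $a_l=|\{v<\rho_l/2\}\cap B_{\rho_l}|$. The Sobolev inequality for $(\rho_l/2-v)_+$ in $B_{\rho_{l+1}}$ yields $a_{l+1}\le C^{l+1}a_l^{p_j^*/p_j}$. Hence $a_l\to0$ if $a_0$ is small.

\step{Step 2} If $|\{u>M\}\cap B|\ge\nu|B|$ with $M,\nu>0$, then $u\ge c(\nu)M$ in $B$. Let $l\ge2$. One of the levels $k=2^{-l}M,\dots,2^{-2l+1}M$ satisfies $|\{1<v<2\}\cap B_2|\le|B_2|/l$. Fix it, put $a\coloneqq|\{v<1\}\cap B_2|$, and apply Lemma~\ref{lem:cacc} at the level $2k$ with $\rho=2r$ and $\delta=r$. If $j$ is fractional, the double integral gives
\[
a\,\nu\,(2^l-2)^{p_j-1}\le C.
\]
If $j$ is local, then $E_j((2-v)_+;B_2)\le C$. The Poincar\'e inequality for $\min\{1,(2-v)_+\}$ and H\"older's inequality give
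\[
a\,\nu\le C\int_{B_2\cap\{1<v<2\}}|\nabla v|\,dx\le Cl^{-(p_j-1)/p_j}.
\]
In both cases $a\le\varepsilon_0$ if $l=l(\nu)$ is large, and Step 1 gives $u\ge4^{-l}M$ in $B$. Applying this to large balls shows that $u>0$.

\step{Step 3} Proof of \eqref{eq:weak}. By Step 2 there is $c_0\in(0,1)$ such that, if $u>M$ on at least half of a cube $Q$, then $u>c_0M$ in $3Q$. Let $Q_0$ be the cube circumscribed about $B$, and $A_l\coloneqq\{u>c_0^{-l}m\}\cap Q_0$ for $l\ge0$. By the definition of $m$, the density of $A_{l+1}$ in $Q_0$ is less than $\frac12$. The maximal dyadic subcubes in which this density is at least $\frac12$ cover almost all of $A_{l+1}$. Their parents lie in $A_l$, and in each parent the density is less than $\frac12$. Thus $|A_{l+1}|\le\frac12|A_l|$, which implies \eqref{eq:weak}.

\step{Step 4} Proof of \eqref{eq:tail}. By \eqref{eq:weak}, $u\le C_1m$ on half of $B$ for some constant $C_1$. Apply Lemma~\ref{lem:cacc} with $k=2C_1m$ and $\rho=\delta=r$. Since $u^{p_i-1}\le C(u-k)_+^{p_i-1}+Ck^{p_i-1}$, and $|x-y|\le2|y-x_0|$ for $x\in B$ and $y\notin B$, we obtain \eqref{eq:tail} after dividing by $mr^N$.
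\end{proof}

\subsection{Estimates for solutions}
We shall allow nonlinearities $f\colon[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{eq:f}
f\text{ is continuous and non-decreasing},\qquad 0<tf(t)\le\theta F(t)\quad\text{for }t>0,
\end{equation}
where $F(t)=\int_0^tf$. Then $F(t)\le tf(t)$ and $F(t)/t^\theta$ is non-increasing. The power $t^q$ satisfies \eqref{eq:f} with $\theta=q+1$.

\begin{lemma}\label{lem:sol}
Assume \eqref{eq:f}, let $u\not\equiv0$ be a solution of $\Lc u=f(u)$, and set
\[
Z(R)\coloneqq R^N\Lambda(m(2R),R).
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\rho,\delta>0$ we have $X(\rho)\le\int_{B_{\rho+\delta}}uf(u)\,dx+CY(\rho+\delta,\delta)$.
\item There is $\beta>0$ such that, for $0<\delta\le R\le\rho\le2R$ and $\varepsilon\in(0,1]$,
\[
Y(\rho,\delta)\le\varepsilon X(\rho)+C_\varepsilon(R/\delta)^\beta Z(R).
\]
\item We have $R^NF(m(2R))\le CZ(R)$. As $R\to\infty$, $Z(R)$ stays bounded if $\theta\le P_-$, and tends to $0$ if $\theta<P_-$.
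\end{enumerate}
\end{lemma}

\begin{proof}
(a) Test the equation with $\eta^bu$. The contribution of $B_\rho$, or of $B_\rho\times B_\rho$, is exactly $X(\rho)$. By \eqref{eq:alg} and \eqref{eq:eta}, the rest of $B_{\rho+\delta}$, or of $B_{\rho+\delta}\times B_{\rho+\delta}$, contributes at least $-CY(\rho+\delta,\delta)$. If $\eta(x)\ne0$ and $y\notin B_{\rho+\delta}$, then $|x-y|\ge\delta/2$ and the numerator is at least $-u(x)u(y)^{p_i-1}$. As in \cite[Lemma~2.5]{WX1}, we use the tail estimate centered at $x$. By \eqref{eq:tail} in $B_{\delta/2}(x)$, where $m\le u(x)$, these pairs also contribute at least $-CY(\rho+\delta,\delta)$.

(b) Let $v\coloneqq u(R\,\cdot)/m(2R)$ and $D\coloneqq B_{\rho/R}$. By \eqref{eq:weak}, $\int_Dv^{\gamma/2}\le C$. Interpolation between $L^{\gamma/2}$ and $L^{p_i^*}$ gives
\[
\int_Dv^{p_i}\le C\Big(E_i(v;D)+\int_Dv^{p_i}\Big)^{\vartheta_i}\qquad\text{with }\vartheta_i\in(0,1).
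\]
Hence $\int_Dv^{p_i}\le\varepsilon'E_i(v;D)+C\varepsilon'^{-\vartheta_i/(1-\vartheta_i)}$ for $\varepsilon'\in(0,1]$. Take $\varepsilon'=\varepsilon(\delta/R)^{s_ip_i}$, scale back and sum over $i$.

(c) Write $m=m(2R)$. By \eqref{eq:tail}, $F(m)\le mf(m)\le C\Lambda(m,R)$. Let $j$ be dominant for $(m,R)$. Since $m\le u(0)$, we get $m^\theta\le C'm^{p_j}R^{-s_jp_j}$, where $C'$ depends on $u$ and $f$ but not on $R$. For large $R$ this forces $p_j<\theta$ and $m^{\theta-p_j}\le C'R^{-s_jp_j}$. Therefore $Z(R)$ is at most a constant times $R$ to the power
\[
N-\frac{\theta s_jp_j}{\theta-p_j}=\frac{(N-s_jp_j)(\theta-p_j^*)}{\theta-p_j}.\qedhere
\]
\end{proof}

%=====================================================================
\section{A Pohozaev inequality with remainder}\label{sec:poh}

\subsection{Expansion of sets on a line}
We recall the deformation of \cite{WX1}. Call a set $U\subset\R$ \emph{elementary} if it is a finite union of bounded open intervals with disjoint closures. As $\lambda$ increases from $1$, let each interval keep its midpoint while its length grows proportionally to $\lambda$. When intervals touch, merge them and continue. Denote the result by $U(\lambda)$. This evolution preserves inclusion: nested intervals remain nested, and if two intervals touch, then the intervals containing them coincide or touch.

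For a bounded open $U\subset\R$, let $T_\lambda U$ be the union of the sets $U'(\lambda)$ over all elementary $U'\Subset U$. The map $T_\lambda$ preserves inclusion. Exhausting $U$ by an increasing sequence of elementary sets, we see that
\begin{equation}\label{eq:T}
U\subset T_\lambda U,\qquad|T_\lambda U|=\lambda|U|,\qquad\operatorname{dist}(a,U)\le(\lambda-1)|U|\quad\text{for }a\in T_\lambda U.
\end{equation}
We measure the asymmetry of a pair of bounded open sets by
\[
\Delta(U,V)\coloneqq\int_U\int_V(a-a')^2\,da'\,da-\tfrac1{12}|U||V|\big(|U|^2+|V|^2\big).
\]
The uniform distribution on $U$ has variance at least $|U|^2/12$, with equality only for intervals. Hence $\Delta\ge0$, and for non-empty sets $\Delta(U,V)=0$ if and only if $U$ and $V$ are, up to null sets, intervals with the same midpoint.

The first assertion below is the classical monotonicity of continuous Steiner symmetrization \cite{Bro95}. Strict versions appear in \cite{CHVY19,DV23}. We need a bound that does not depend on the number of components.

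\begin{lemma}[Gain on a pair of lines]\label{lem:1d}
Let $U,V\subset\R$ be bounded and open, let $\lambda\ge1$, and let $K$ be even, continuous and non-increasing on $[0,\infty)$. Then
\[
\Gamma_K(U,V;\lambda)\coloneqq\int_{T_\lambda U}\int_{T_\lambda V}K(a-a')\,da'\,da-\int_{\lambda U}\int_{\lambda V}K(a-a')\,da'\,da\ \ge\ 0.
\]
For $G(a)=e^{-a^2}$ and $D\ge\diam(U\cup V)$,
\begin{equation}\label{eq:gain}
\Gamma_G(U,V;\lambda)\ge(\lambda-1)\,e^{-\lambda^2D^2}\Delta(U,V).
\end{equation}
\end{lemma}

\begin{proof}
By exhaustion we may assume that $U$ and $V$ are elementary. For $\mu\in[1,\lambda]$ let $U_\mu\coloneqq(\lambda/\mu)U(\mu)$, and define $V_\mu$ in the same way. These sets have constant measure and depend continuously on $\mu$ in $L^1$. Between mergers, components $I$ of $U_\mu$ and $I'$ of $V_\mu$ have constant lengths, and the distance $d_{II'}$ between their midpoints is proportional to $1/\mu$. The integral $\int_I\int_{I'}K$ is a non-increasing function of $d_{II'}$, since it is a convolution of symmetric non-increasing functions. This proves that $\Gamma_K\ge0$.

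By comparison with an interval containing $U\cup V$, the set $U_\mu\cup V_\mu$ has diameter at most $\lambda D$. The function $G(a)+e^{-\lambda^2D^2}a^2$ is non-increasing on $[0,\lambda D]$, so the previous argument applies to it. With $\Delta_\mu\coloneqq\Delta(U_\mu,V_\mu)$ we obtain
\[
\Gamma_G(U,V;\lambda)\ge e^{-\lambda^2D^2}(\Delta_1-\Delta_\lambda).
\]
Let $\Sigma_\mu\coloneqq\sum_{I,I'}|I||I'|d_{II'}^2$. Then
\[
\int_{U_\mu}\int_{V_\mu}(a-a')^2=\Sigma_\mu+\tfrac1{12}\sum_{I,I'}|I||I'|\big(|I|^2+|I'|^2\big).
\]
It follows that $\Delta_\mu\le\Sigma_\mu$ and, between mergers, $\mu\frac d{d\mu}\Delta_\mu=-2\Sigma_\mu\le-2\Delta_\mu$. Thus $\Delta_\lambda\le\lambda^{-2}\Delta_1$. Since $\Delta_1=\lambda^4\Delta(U,V)$ and $\lambda^4-\lambda^2\ge\lambda-1$, \eqref{eq:gain} follows.
\end{proof}

\subsection{Expansion of functions}
Fix a unit vector $\xi$, and identify each line $y+\R\xi$, $y\in\xi^\perp$, with $\R$. For a bounded open $A\subset\RN$, define $T_\lambda A$ line by line. This set is open, because a compact subset of one section of $A$ is contained in all nearby sections.

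Let $\mathcal C$ be the class of non-negative, bounded, lower semicontinuous functions with compact support. For $w\in\mathcal C$, the set $T_\lambda\{w>\tau\}$ is the union of the sets $T_\lambda\{w>\tau'\}$ with $\tau'>\tau$. Hence there is a function $T_\lambda w\in\mathcal C$ such that
\[
\{T_\lambda w>\tau\}=T_\lambda\{w>\tau\}\quad\text{for all }\tau>0,
\]
and $T_\lambda w\ge w$. It is equimeasurable with the stretched function $S_\lambda w(y+a\xi)\coloneqq w(y+a\xi/\lambda)$.

\begin{lemma}[Energy of the expansion]\label{lem:energy}
Let $w\in\mathcal C$ with $E(w)<\infty$, and let $1\le\lambda\le2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E_i(T_\lambda w)\le E_i(S_\lambda w)<\infty$ for every $i$.
\item Let $U_{y,\tau}(w)\coloneqq\{a:w(y+a\xi)>\tau\}$. If $j$ is fractional, then
\[
E_j(S_\lambda w)-E_j(T_\lambda w)\ge c\int\Gamma_G\big(U_{y,\sigma}(w),U_{y',\tau}(w);\lambda\big)\,d\Pi,
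\]
where $d\Pi\coloneqq(\sigma-\tau)^{p_j-2}e^{-|y-y'|^2}dy\,dy'\,d\sigma\,d\tau$ on $\{y,y'\in\xi^\perp,\ 0<\tau<\sigma\}$.
\item If $\xi$ runs through an orthonormal basis, then
\[
\sum_\xi\big(J(S_\lambda w)-J(w)\big)\le N(\lambda-1)\sum_{i=1}^n\frac{E_i(w)}{p_i^*}+C(\lambda-1)^2E(w).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After a change of variables, stretching multiplies the integrand of $E_i(w)$ by
\[
\lambda^2\big(1+(\lambda^2-1)\zeta^2\big)^{-(N+s_ip_i)/2}\qquad\text{or}\qquad\lambda\big(1+(\lambda^{-2}-1)\zeta^2\big)^{p_i/2}.
\]
Here $\zeta$ is the cosine of the angle between $\xi$ and $x-y$ in the fractional case, and between $\xi$ and $\nabla w$ in the local case. The derivatives at $\lambda=1$ are $2-(N+s_ip_i)\zeta^2$ and $1-p_i\zeta^2$. In both cases their sum over a basis is $N-s_ip_i=Np_i/p_i^*$. This proves (c) and the finiteness in (a).

For a radially non-increasing kernel $K\ge0$ on $\RN$ and $p>1$, put $Q_K(w)\coloneqq\iint|w(x)-w(x')|^pK(x-x')\,dx\,dx'$. If $K$ is continuous and integrable, the layer-cake formula gives
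\[
Q_K(w)=2p(p-1)\iint_{0<\tau<\sigma}(\sigma-\tau)^{p-2}\Big(\|K\|_1|\{w>\sigma\}|-\int_{\{w>\sigma\}}\int_{\{w>\tau\}}K\Big)d\sigma\,d\tau.
\]
The first term in the parentheses is the same for $S_\lambda w$ and $T_\lambda w$. Applying Lemma~\ref{lem:1d} on each pair of lines, we get $Q_K(T_\lambda w)\le Q_K(S_\lambda w)$. For $K_0(z)=e^{-|z|^2}$ and $p=p_j$, the difference is $2p(p-1)$ times the integral in (b).

If $j$ is fractional and $\varepsilon>0$ is small, then $K(z)=|z|^{-N-s_jp_j}-\varepsilon K_0(z)$ is non-negative and radially non-increasing. The inequality for $\min\{K,l\}$ passes to the limit as $l\to\infty$. This proves (b), and (a) for fractional indices.

For local indices we use the Bourgain--Brezis--Mironescu formula \cite{BBM01,Bre02}. For $v\in L^p(\RN)$, $p>1$, it says that $\varepsilon^{-N-p}Q_{K_0(\cdot/\varepsilon)}(v)$ tends to a fixed positive multiple of $\int|\nabla v|^p$ as $\varepsilon\to0$, and to $+\infty$ if $v\notin W^{1,p}$.
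\end{proof}

\subsection{The local inequality}
Let $u\ge0$ be continuous, and write $U_{y,\tau}=U_{y,\tau}(u)$. A \emph{$\rho$-window} for $(y,\tau)$ is an open interval $W$ of the line $y+\R\xi$ with both endpoints in $B_\rho\cap\{u<\tau\}$. Set
\[
\omega_\rho(y,\sigma,y',\tau)\coloneqq\sup_{W,W'}e^{-\diam(W\cup W')^2}\Delta(U_{y,\sigma}\cap W,\,U_{y',\tau}\cap W'),
\]
where $W$ and $W'$ are $\rho$-windows for $(y,\sigma)$ and $(y',\tau)$, and $\sup\emptyset=0$. Rational endpoints suffice, so $\omega_\rho$ is measurable, jointly with $\xi$. We fix a fractional index $j$ and define the \emph{asymmetry} of $u$ in $B_\rho$ by
\[
\A(\rho)\coloneqq\int_{S^{N-1}}\int\omega_\rho\,d\Pi\,d\xi,
\]
where $d\xi$ is the normalized surface measure. This is non-decreasing in $\rho$. If there is no fractional index, we set $\A\coloneqq0$.

\begin{proposition}[Local Pohozaev inequality]\label{prop:poh}
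Let $f\ge0$ be continuous, and let $u$ be a super-solution of $\Lc u=f(u)$. Let $0<\delta<\rho$ and $\pi(\tau)\coloneqq2|\{u\ge\tau\}\cap B_\rho|/|B_\delta|$. Then
\begin{multline}\label{eq:poh}
\int_0^\infty(1-\pi(\tau))_+\,f(\tau)\,|\{u>\tau\}\cap B_{\rho-\delta}|\,d\tau+c\,\A(\rho)\\
\le\sum_{i=1}^n\frac{E_i(u;B_\rho)}{p_i^*}+C\big[X(\rho+\delta)-X(\rho)+Y(\rho+\delta,\delta)\big].
\end{multline}
\end{proposition}

\begin{proof}
Consider
\[
\mathcal K\coloneqq\{w\in\mathcal C:\ E(w)<\infty,\ w\le u\text{ in }\RN,\ w=u\text{ in }B_\rho\},\qquad\kappa\coloneqq\inf_{\mathcal K}J.
\]
Note that $\eta u\in\mathcal K$.

\step{Step 1} For every $w\in\mathcal K$, $\lambda\in[1,2]$ and direction $\xi$,
\begin{equation}\label{eq:super}
\int_{B_\rho}f(u)\,(T_\lambda w-w)\,dx\le J(T_\lambda w)-\kappa.
\end{equation}
Let $z=T_\lambda w$, $v=\min\{z,u\}$ and $\varphi=z-v=(z-u)_+$. In the definition of $v$ we may multiply $u$ by a cut-off equal to $1$ on the support of $z$, so $E(v)<\infty$. Since $z\ge w$, we have $v\in\mathcal K$, and $\varphi$ is a test function.

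We claim that $\E_i(v,\varphi)\ge\E_i(u,\varphi)$. For local $i$ equality holds, because $\nabla v=\nabla u$ a.e.\ in $\{\varphi>0\}$. For fractional $i$, if $\varphi(x)>\varphi(y)$, then $v(x)=u(x)$ and $v(y)\le u(y)$, so the claim follows from the monotonicity of $\Psi_{p_i}$. By the convexity of $J$,
\[
J(z)-\kappa\ge J(z)-J(v)\ge\E(v,\varphi)\ge\E(u,\varphi)\ge\int_{B_\rho}f(u)\varphi\,dx.
\]
This is \eqref{eq:super}, since $\varphi=z-w$ in $B_\rho$.

\step{Step 2} Upper bound. Let $t_l=2^{-l}$ and $\lambda_l=1+t_l$, and write $T_l$, $S_l$ for $T_{\lambda_l}$, $S_{\lambda_l}$. Choose $w_l\in\mathcal K$ with $J(w_l)\le\kappa+t_l^2$, and set
\[
M_l(\xi)\coloneqq\frac1{t_l}\int_{B_\rho}f(u)(T_lw_l-w_l)\,dx+\frac{J(S_lw_l)-J(T_lw_l)}{t_l}.
\]
By \eqref{eq:super} and Lemma~\ref{lem:energy}(c), for every orthonormal basis,
\[
\frac1N\sum_\xi M_l(\xi)\le\sum_i\frac{E_i(w_l)}{p_i^*}+o(1).
\]
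Each difference $E_i(w_l)-E_i(u;B_\rho)$ is non-negative, and $p_i^*>p_i>1$. Therefore
\[
\sum_i\frac{E_i(w_l)-E_i(u;B_\rho)}{p_i^*}\le J(w_l)-J(u;B_\rho)\le J(\eta u)-J(u;B_\rho)+t_l^2\le E(\eta u)-X(\rho)+t_l^2.
\]
In view of \eqref{eq:cut}, $\limsup_l\frac1N\sum_\xi M_l(\xi)$ is at most the right-hand side of \eqref{eq:poh}.

\step{Step 3} Lower bound. Fix $\xi$. The sequence $w_l$ is bounded in $L^{p_1^*}$, so for each $\tau>0$ the integrals $\int_{\xi^\perp}|U_{y,\tau}(w_l)|\,dy$ are bounded. As $\sum t_l<\infty$, we get $t_l|U_{y,\tau}(w_l)|\to0$ for a.e.\ $(y,\tau)$.

Fix such a pair and a $\rho$-window $W$ for it. Since $w_l\le u$, the section $U^l\coloneqq U_{y,\tau}(w_l)$ avoids a neighborhood of the endpoints of $W$ which does not depend on $l$. It splits into $U'\coloneqq U_{y,\tau}\cap W$, also independent of $l$, and $U^l\setminus\overline W$. By \eqref{eq:T}, for large $l$ the set $T_lU'$ lies in $W$, and $T_l(U^l\setminus\overline W)$ does not meet $W$. Both are contained in $T_lU^l$. Comparing measures, we find that up to a null set
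\begin{equation}\label{eq:split}
T_lU^l=T_lU'\,\sqcup\,T_l(U^l\setminus\overline W).
\end{equation}
The set $T_lU'\setminus U'$ has measure $t_l|U'|$ and is contained in $(T_lU^l\setminus U^l)\cap B_\rho$. On it $\tau-o(1)\le u\le\tau$, by \eqref{eq:T} and the continuity of $u$. Hence
\begin{equation}\label{eq:low1}
\liminf_{l\to\infty}\frac1{t_l}\int_{(T_lU^l\setminus U^l)\cap B_\rho}f(u)\,da\ge f(\tau)\,|U_{y,\tau}\cap W|.
\end{equation}
For two lines, each with a level and a window, \eqref{eq:split} decomposes $\Gamma_G$ into four terms, all non-negative by Lemma~\ref{lem:1d}. We keep the term coming from the two windows and apply \eqref{eq:gain} to it. This gives, $\Pi$-almost everywhere,
\begin{equation}\label{eq:low2}
\liminf_{l\to\infty}\frac1{t_l}\Gamma_G\big(U_{y,\sigma}(w_l),U_{y',\tau}(w_l);\lambda_l\big)\ge\omega_\rho(y,\sigma,y',\tau).
\end{equation}
Let $H(\xi,\tau)\subset\RN$ be the set of points of $\{u>\tau\}$ that lie in a $\rho$-window at level $\tau$. Two windows of a line are contained in a third one, so the supremum of $|U_{y,\tau}\cap W|$ is the measure of the corresponding section of $H(\xi,\tau)$. The layer-cake formula for $T_lw_l-w_l$, Lemma~\ref{lem:energy}(a),(b), the bounds \eqref{eq:low1} and \eqref{eq:low2}, and Fatou's lemma now yield
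\[
\liminf_{l\to\infty}M_l(\xi)\ge\int_0^\infty f(\tau)\,|H(\xi,\tau)|\,d\tau+c\int\omega_\rho\,d\Pi,
\]
where the last term is omitted if there is no fractional index.

\step{Step 4} Averaging. Let $x\in B_{\rho-\delta}$ with $u(x)>\tau$. If $x\notin H(\xi,\tau)$, one of the two segments of length $\delta$ starting at $x$ in the directions $\pm\xi$ lies in $\{u\ge\tau\}\cap B_\rho$. By polar coordinates, the set of such $\xi$ has normalized measure at most $\pi(\tau)$. Thus
\[
\int_{S^{N-1}}|H(\xi,\tau)|\,d\xi\ge(1-\pi(\tau))_+\,|\{u>\tau\}\cap B_{\rho-\delta}|.
\]
We combine Steps 2 and 3 and average over all orthonormal bases to obtain \eqref{eq:poh}.
\end{proof}

%=====================================================================
\section{Existence of solutions}\label{sec:existence}

Here we prove Theorem~\ref{thm:main}(ii). The exponents in question are those with $P_-<q+1<P_+$ or $q+1\ge P_+$, and we treat the two ranges separately, as is done for $-\Delta+(-\Delta)^s$ in \cite{SWX26,WX2}. We work in the reflexive space
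\[
\X\coloneqq\{u\in L^{P_-}(\RN)\cap L^{P_+}(\RN):\ E(u)<\infty\}\subset\DL,
\]
normed by $\sum_iE_i(u)^{1/p_i}$. Symmetric decreasing rearrangement does not increase any $E_i$ \cite{AL89}.

\subsection{Boundedness and continuity}

\begin{lemma}\label{lem:reg}
Let $0\le u\in\X$ and $g\ge0$ satisfy $\E(u,\varphi)=\int g\varphi$ for all $\varphi\in\X$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $g\le M(1+u^{P_+-1})$, then $u$ is bounded. If $g\le M$, the bound depends on $u$ and $g$ only through $M$ and $\|u\|_{P_+}$.
\item Suppose that $u,g\le M$ and that some index is fractional. For every $\varepsilon>0$ there is $\nu=\nu(\varepsilon,M)>0$ such that, for all $h\in\RN$,
\[
|\{u(\cdot+h)-u>\varepsilon\}|\le\nu\quad\Longrightarrow\quad u(\cdot+h)-u\le2\varepsilon\ \text{ a.e.}
\]
In particular, $u$ has a uniformly continuous representative.
\item A family of radially non-increasing functions $u$ as above, with $u,g\le M$ and $u\to0$ at infinity uniformly, is equicontinuous.
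\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the constants may depend on $M$.

(a) Write $P=P_+=p_j^*$ and $p=p_j$. For $k\ge1$ let $\varphi=(u-k)_+$ and $A_k=\{u>k\}$. Since $E_j(\varphi)\le\E(u,\varphi)$,
\[
\|\varphi\|_P^p\le C\|\varphi\|_P^P+Ck^{P-1}|A_k|^{1-1/P}\|\varphi\|_P.
\]
For large $k$ the first term can be absorbed, and $\|\varphi\|_P^P\le C(k^P|A_k|)^\chi$ with $\chi=\frac{P-1}{p-1}>1$. The numbers $a_l=k^P|A_{(2-2^{-l})k}|$ then satisfy $a_{l+1}\le C^{l+1}a_l^\chi$. As $a_0\to0$ when $k\to\infty$, we conclude that $u\le2k$ for some $k$. If $g\le M$, then $\|\varphi\|_P^P\le C|A_k|^\chi$ for all $k\ge1$. We then iterate with $a_l=|A_{(2-2^{-l})k}|$, noting that $a_0\le k^{-P}\|u\|_P^P$.

(b) Let $v=u(\cdot+h)-u$, $A=\{v>\varepsilon\}$ and $\varphi=(v-2\varepsilon)_+\in\X\cap L^1$. We have
\[
\E(u(\cdot+h),\varphi)-\E(u,\varphi)\le M\int\varphi,
\]
and every integrand on the left is non-negative. Let $j$ be fractional. If $\varphi(x)>0$ and $y\notin A$, the two arguments of $\Psi_{p_j}$ lie in $[-M,M]$ and differ by at least $\varepsilon$. Moreover, $\int_{\RN\setminus A}|x-y|^{-N-s_jp_j}dy\ge c|A|^{-s_jp_j/N}$ by \cite[Lemma~6.1]{DNPV12}. So the left-hand side is at least $c(\varepsilon)\nu^{-s_jp_j/N}\int\varphi$, which forces $\varphi=0$ for small $\nu$. The last assertion follows from the continuity of translations in $L^{P_+}$.

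(c) The super-level sets of $u$ are balls, so $\int_{B_r}|u(\cdot+h)-u|\le Cr^{N-1}|h|$ for $|h|\le1\le r$. By the uniform decay, $\{u(\cdot+h)-u>\varepsilon\}$ lies in a fixed ball. Its measure therefore tends to $0$ uniformly as $h\to0$, and (b) applies if some index is fractional. If all the indices are local, integration of the equation over $B_r$ gives $\sum_i|u'(r)|^{p_i-1}\le Mr$ for a.e.\ $r$.
\end{proof}

\subsection{Between the Sobolev exponents}

\begin{proposition}\label{prop:ex1}
If $P_-<q+1<P_+$, then \eqref{eq:LE} has a bounded, positive, radially non-increasing solution in $\X$.
\end{proposition}

\begin{proof}
Let $\mathcal I(u)=J(u)-\frac1{q+1}\int|u|^{q+1}$ and $u_\lambda=u(\cdot/\lambda)$. For $u\in\X\setminus\{0\}$, the function
\begin{equation}\label{eq:fiber}
\mathcal I(u_\lambda)=\sum_i\frac{\lambda^{N-s_ip_i}}{p_i}E_i(u)-\frac{\lambda^N}{q+1}\int|u|^{q+1}
\end{equation}
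has a unique maximum point $\lambda(u)>0$, which depends continuously on $u$. Denote the maximum by $\Phi(u)$. Take a minimizing sequence $u_l$ for $\Phi$. We may assume that $u_l\ge0$ is radially non-increasing and $\lambda(u_l)=1$. Then
\[
\sum_i\frac{E_i(u_l)}{p_i^*}=\frac1{q+1}\int u_l^{q+1},\qquad\Phi(u_l)=\sum_i\frac{s_i}NE_i(u_l).
\]
So $u_l$ is bounded in $\X$. Also $E(u_l)\le C\int u_l^{q+1}\le C\sum_iE(u_l)^{p_i^*/p_i}$, so $\int u_l^{q+1}$ is bounded away from $0$.

By monotonicity, $u_l\le C\min\{|x|^{-N/P_-},|x|^{-N/P_+}\}$, and this function belongs to $L^{q+1}$. By Helly's theorem, a subsequence converges in $L^{q+1}$, and weakly in $\X$, to some $u\ne0$. Lower semicontinuity in \eqref{eq:fiber}, for each $\lambda$, shows that $u$ minimizes $\Phi$. After a dilation, $\lambda(u)=1$.

For $\varphi\in\X$ and $\lambda=\lambda(u+\varepsilon\varphi)$ we have $\mathcal I((u+\varepsilon\varphi)_\lambda)\ge\Phi(u)\ge\mathcal I(u_\lambda)$. We divide the difference of the outer terms by $\varepsilon$ and let $\varepsilon\to0^\pm$. By \eqref{eq:fiber} this gives $\E(u,\varphi)=\int u^q\varphi$. Finally, $u$ is bounded and continuous by Lemma~\ref{lem:reg}, and positive by Proposition~\ref{prop:harnack}.
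\end{proof}

\subsection{From the largest Sobolev exponent on}
As in \cite{WX2}, we prescribe the value at the origin. The free parameter will be a constant added to the source.

\begin{proposition}\label{prop:ex2}
If $q+1\ge P_+$, then \eqref{eq:LE} has a positive, radially non-increasing solution with $u(0)=1$.
\end{proposition}

\begin{proof}
\step{Step 1} An approximate problem. Fix an integer $R\ge1$. If $g\ge0$ is bounded, radially non-increasing and zero outside $B_R$, let $\mathcal Gg$ be the unique minimizer of $J(u)-\int gu$ in $\X$. By rearrangement, it is non-negative and radially non-increasing. For uniformly bounded $g$, these minimizers are bounded in $\X$ and hence decay uniformly. By Lemma~\ref{lem:reg} they form a relatively compact subset of $C(\overline{B_R})$. Uniqueness then shows that $\mathcal G$ is continuous for the uniform norms on $B_R$. By \eqref{eq:tail}, there is $\Theta>0$ such that $\mathcal Gg(0)>1$ whenever $g\ge\Theta$ in $B_R$.

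Let $v\colon\overline{B_R}\to[0,1]$ be continuous and radially non-increasing, and let $\sigma\in[-1,\Theta]$. Put $u=\mathcal G((v^q+\sigma)_+\one_{B_R})$, and let $\sigma'$ be the point of $[-1,\Theta]$ nearest to $\sigma+1-u(0)$. By Schauder's theorem, the map $(v,\sigma)\mapsto(\min\{u,1\},\sigma')$ has a fixed point. There $\sigma\ne-1$, since otherwise $u=0$ and $\sigma'=0$. Also $\sigma\ne\Theta$, since otherwise $u(0)>1$. Hence $u(0)=1$ and
\[
\Lc u=f(u)\one_{B_R},\qquad f(t)\coloneqq(t^q+\sigma)_+.
\]

\step{Step 2} We have $\sigma>0$. By minimality, $J(u)-J(u_\lambda)\le\int_{B_R}f(u)(u-u_\lambda)$, where $u_\lambda=u(\cdot/\lambda)$. For $\tau\in(0,1)$, the set $\{u>\tau\}$ is a ball on whose boundary $u=\tau$. It is contained in $B_R$ exactly when $\tau\ge m(R)$. We use the layer-cake formula, divide by $N(1-\lambda)$ and let $\lambda\to1^-$. Dominated convergence gives
\[
\sum_i\frac{E_i(u)}{p_i^*}\le\int_{m(R)}^1f(\tau)\,|\{u>\tau\}|\,d\tau=\int_{B_R}\big(F(u)-F(m(R))\big)\,dx.
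\]
Since $q+1\ge P_+$, the left-hand side is at least $\frac1{q+1}E(u)=\frac1{q+1}\int_{B_R}uf(u)$. If $\sigma=0$, this is impossible because $m(R)>0$. If $-1<\sigma<0$, it is impossible because $(q+1)F(t)\le tf(t)$, with strict inequality near $t=1$.

\step{Step 3} The limit $R\to\infty$. Denote the fixed point by $(u_R,\sigma_R)$. By \eqref{eq:tail},
\[
u_R(x)^q+\sigma_R\le C\sum_i|x|^{-s_ip_i}\qquad\text{for }0<|x|\le R.
\]
Thus $\sigma_R\to0$, and the sequence $u_R$ decays uniformly. By Lemma~\ref{lem:reg}(c), a subsequence converges uniformly to a continuous $u$ with $u(0)=1$. Lemma~\ref{lem:cacc} with $k=2$ bounds $E(u_R;B_r)$ for each $r$. It follows that $u\in\DL$ and that $\E_i(u_R,\varphi)\to\E_i(u,\varphi)$ for fractional $i$ and every test function $\varphi$.

For the local terms, let $0\le\zeta\in C_c^\infty$ and $\varphi_R=\zeta(u_R-u)$. The equation gives $\E(u_R,\varphi_R)\to0$, and weak convergence gives $\E(u,\varphi_R)\to0$. By the product rule, each $\E_i(u_R,\varphi_R)-\E_i(u,\varphi_R)$ is the sum of a non-negative term and of $O(\|u_R-u\|_\infty)$. Hence, for local $i$,
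\[
\int\zeta\,\big(\Psi_{p_i}(\nabla u_R)-\Psi_{p_i}(\nabla u)\big)\cdot\nabla(u_R-u)\,dx\to0.
\]
So $\nabla u_R\to\nabla u$ a.e.\ along a subsequence, and these terms pass to the limit too. Therefore $\Lc u=u^q$, and $u>0$ by Proposition~\ref{prop:harnack}.
\end{proof}

%=====================================================================
\section{The Liouville-type theorem}\label{sec:liouville}

Theorem~\ref{thm:main}(i) is the case $f(t)=t^q$ of the following result. We shall use the standard iteration lemma \cite[Lemma~6.1]{Giu03}: if $X\ge0$ is bounded on $[R,2R]$, $\vartheta\in(0,1)$, $a,a'\ge0$ and
\begin{equation}\label{eq:iter}
X(r)\le\vartheta X(r')+a\Big(\frac R{r'-r}\Big)^\beta+a'\qquad\text{for }R\le r<r'\le2R,
\end{equation}
then $X(R)\le C(\vartheta,\beta)(a+a')$.

\begin{theorem}[Liouville-type theorem]\label{thm:liouville}
Let $f$ satisfy \eqref{eq:f} with $\theta<P_-$. Then $\Lc u=f(u)$ has no solution $u\not\equiv0$ in $\RN$.
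\end{theorem}

\begin{proof}
Suppose that $u\not\equiv0$ is a solution. The constants below may depend on $\theta$, and $\beta$ may increase from line to line. Fix $\varepsilon\in(0,1)$ with $(1-\varepsilon)/\theta>1/P_-$. Let $R\le r<r'\le2R$, and apply Proposition~\ref{prop:poh} with $\delta=(r'-r)/3$ and $\rho=r+2\delta$.

By \eqref{eq:weak} in $B_{2R}$, we have $\pi(\tau)\le\varepsilon$ for all $\tau\ge M\coloneqq C(R/\delta)^{N/\gamma}m(2R)$, where $C\ge1$. Since $F(t)/t^\theta$ is non-increasing, Lemma~\ref{lem:sol}(c) gives $R^NF(M)\le C(R/\delta)^\beta Z(R)$. So the left-hand side of \eqref{eq:poh} is at least
\[
(1-\varepsilon)\int_{B_{r+\delta}}F(u)\,dx-C(R/\delta)^\beta Z(R).
\]
By \eqref{eq:f} and Lemma~\ref{lem:sol}(a), $\theta\int_{B_{r+\delta}}F(u)\ge X(r)-CY(r',\delta)$. The right-hand side of \eqref{eq:poh} is at most
\[
\frac{X(r)}{P_-}+C\big[X(r')-X(r)+Y(r',\delta)\big].
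\]
By the choice of $\varepsilon$, we arrive at
\[
X(r)\le C_0\big[X(r')-X(r)+Y(r',\delta)\big]+C(R/\delta)^\beta Z(R).
\]
Lemma~\ref{lem:sol}(b) bounds $C_0Y(r',\delta)$ by $\frac12X(r')+C(R/\delta)^\beta Z(R)$. Hence \eqref{eq:iter} holds with $\vartheta=(C_0+\frac12)/(C_0+1)$, $a=CZ(R)$ and $a'=0$. We conclude that
\[
E(u;B_R)\le CZ(R)\qquad\text{for every }R>0.
\]
By Lemma~\ref{lem:sol}(c), $Z(R)\to0$ as $R\to\infty$. So $u$ is a positive constant, which contradicts $f>0$ on $(0,\infty)$.
\end{proof}

%=====================================================================
\section{Symmetry at the Sobolev exponent}\label{sec:sym}

When $q+1=P_-$, the terms that were compared in the previous proof cancel. What is left consists of the asymmetry and of the energies with $p_i^*>P_-$.

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Let $\theta=q+1=P_-$ and $\alpha=N/\theta$. Here the constants may depend on $u$, and $R\ge1$. By Lemma~\ref{lem:sol}(c),
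\begin{equation}\label{eq:m}
Z(R)\le C,\qquad m(2R)\le CR^{-\alpha}.
\end{equation}

\step{Step 1} The cancellation. Apply Proposition~\ref{prop:poh} with $\rho=3R$ and $\delta=R$. By \eqref{eq:weak} and \eqref{eq:m}, $\pi(\tau)\le CR^{-\alpha\gamma}\tau^{-\gamma}$. The integral in \eqref{eq:poh} is therefore at least
\[
\frac1\theta\int_{B_{2R}}u^\theta\,dx-CR^{-\alpha\gamma}\int_{B_{2R}}u^{\theta-\gamma}\,dx.
\]
By Lemma~\ref{lem:sol}(a), $\int_{B_{2R}}u^\theta\ge X(R)-CY(2R,R)$. Hence
\begin{equation}\label{eq:defect}
\sum_{i=1}^n\Big(\frac1\theta-\frac1{p_i^*}\Big)E_i(u;B_R)+c\,\A(3R)\le C\,\mathcal R(R),
\end{equation}
where
\[
\mathcal R(R)\coloneqq X(4R)-X(R)+Y(4R,R)+R^{-\alpha\gamma}\int_{B_{2R}}u^{\theta-\gamma}\,dx.
\]

\step{Step 2} We have $\liminf_{R\to\infty}\mathcal R(R)=0$. Lemma~\ref{lem:sol}(a),(b), the iteration lemma and \eqref{eq:m} give
\begin{equation}\label{eq:XY}
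X(R)\le C\int_{B_{2R}}u^\theta\,dx+C,\qquad Y(2R,R)\le X(2R)+C.
\end{equation}
By \eqref{eq:log}, there is a sequence of integers $L\to\infty$ along which $\int_{B_{16\cdot2^L}}u^\theta=o(L)$. We sum $\mathcal R(2^l)$ over $0\le l\le L$, and write $\rho=2^{L+2}$.

The differences $X(2^{l+2})-X(2^l)$ add up to at most $2X(\rho)=o(L)$. For the second term we use Hardy's inequality $\int|v|^{p_i}|x|^{-s_ip_i}\le CE_i(v)$, valid for compactly supported $v$ since $s_ip_i<N$; see \cite{FS08} for the fractional case. We apply it to $v=\eta u$, where $\eta$ is the cut-off with $\delta=\rho$. By \eqref{eq:cut} and \eqref{eq:XY},
\[
\sum_{l=0}^LY(2^{l+2},2^l)\le C\sum_i\int_{B_\rho}\frac{u^{p_i}}{|x|^{s_ip_i}}\,dx\le C\big[X(2\rho)+Y(2\rho,\rho)\big]=o(L).
\]
For the third term, H\"older's inequality and $\alpha\theta=N$ give
\[
\sum_{l=0}^L2^{-l\alpha\gamma}\int_{B_{2^{l+1}}}u^{\theta-\gamma}\le C\int_{B_\rho}\frac{u^{\theta-\gamma}}{(1+|x|)^{\alpha\gamma}}\le CL^{\gamma/\theta}\Big(\int_{B_\rho}u^\theta\Big)^{1-\gamma/\theta}=o(L).
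\]
Thus $\min_{L/2\le l\le L}\mathcal R(2^l)\to0$ along our sequence.

The left-hand side of \eqref{eq:defect} is a sum of non-negative terms which are non-decreasing in $R$. So all of them vanish. Since $u$ is not constant, $p_i^*=\theta$ for every $i$. Moreover, $\A(\rho)=0$ for all $\rho$.

\step{Step 3} Symmetry in almost every direction. From now on some index is fractional. By a window we mean a $\rho$-window for some $\rho$. By \eqref{eq:weak} and \eqref{eq:m}, $|\{u\ge\tau\}\cap B_R|=o(R^N)$ for each $\tau>0$. Hence, for every $x$ and $\tau$, almost every half-line starting at $x$ meets $\{u<\tau\}$. By Fubini's theorem and Step 2, almost every direction $\xi$ has the following two properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For a.e.\ $(y,\tau)$, every bounded interval is contained in a window.
\item For a.e.\ $(y,\sigma,y',\tau)$, we have $\Delta(U_{y,\sigma}\cap W,U_{y',\tau}\cap W')=0$ for all windows $W$, $W'$.
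\end{enumerate}
In (2) we have dropped the restriction $\tau<\sigma$, as $\Delta$ is symmetric. Call such directions \emph{good}.

Let $\xi$ be good. The set of pairs $(y,\tau)$ with $U_{y,\tau}\ne\emptyset$ has positive measure. For almost all of them, $U_{y,\tau}\cap W$ is an interval up to a null set, for every large window $W$. Since $U_{y,\tau}$ avoids a neighborhood of the endpoints of each window, $U_{y,\tau}$ itself is a bounded interval up to a null set. By (2), almost all these intervals have the same midpoint $c(\xi)$. As $u$ is continuous, it is symmetric with respect to the hyperplane $\{x\cdot\xi=c(\xi)\}$ and non-increasing along the normal lines leaving it.

\step{Step 4} Conclusion. Almost every orthonormal basis consists of good directions. Choose one, and let $x_0$ be the intersection of its $N$ hyperplanes. Then $u$ is even about $x_0$. Let $\xi$ be any good direction. If its hyperplane missed $x_0$, then $u$ would be symmetric with respect to two distinct parallel hyperplanes. It would be periodic in the direction $\xi$, which is impossible because almost all the sections $U_{y,\tau}$ are bounded. So $u$ is invariant under almost every reflection fixing $x_0$, and by continuity under all of them. Therefore $u$ is radial about $x_0$, and it is non-increasing by Step 3.
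\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
Here $n=1$ and $u\in\X$. Since $C_c^\infty(\RN)$ is dense in $\X$ \cite[Theorem~2.1]{BMS16}, the equation may be tested with every $\varphi\in\X$. By Lemma~\ref{lem:reg}(a),(b), $u$ is bounded and continuous. Condition \eqref{eq:log} holds because $u\in L^{q+1}$. So either $u\equiv0$ or Theorem~\ref{thm:sym} applies.
\end{proof}

%=====================================================================
\section{Examples}\label{sec:examples}

We compare $\qs$ with the Serrin exponent $\mathfrak q_{\Lc}=\min_i\frac{N(p_i-1)}{N-s_ip_i}$ found in \cite{DPQ26}. One always has $\mathfrak q_{\Lc}<\qs$. Between the two exponents there are positive super-solutions but no positive solutions.

\begin{example}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item \emph{Three terms.} The operator $-\Delta+(-\Delta_3)^{1/3}+(-\Delta)^{3/4}$ on $\R^5$ is considered in \cite{DPQ26}, where $\mathfrak q_{\Lc}=\frac{10}7$. The numbers $p_i^*$ are $\frac{10}3$, $\frac{15}4$ and $\frac{20}7$, so $\qs=\frac{13}7$. At this exponent no positive solution satisfies \eqref{eq:log}. For $\frac{13}7<q<\frac{11}4$ there is a positive solution of finite energy.

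\item \emph{Different terms select the two thresholds.} For $-\Delta+(-\Delta_4)^{1/8}$ on $\R^3$, the Serrin exponents of the two terms are $3$ and $\frac{18}5$, while their Sobolev exponents are $5$ and $\frac{19}5$. Thus $\mathfrak q_{\Lc}=3$ comes from the Laplacian, and $\qs=\frac{19}5$ from the nonlocal term.

\item \emph{Equal Sobolev exponents.} For $-\Delta+(-\Delta_5)^{1/10}$ on $\R^3$ we have $p_1^*=p_2^*=6$. Positive solutions exist if and only if $q\ge5$, and for $q=5$ every solution in $L^6(\R^3)$ is radial about a point. The same statements hold for $(-\Delta_5)^{1/10}$ alone, for which $s<\frac12-\frac1p$.
\end{enumerate}
\end{example}

\end{document}
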